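\documentclass[oneside]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\BB{\mathcal B}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title{The single-source sandpile is Apollonian almost everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sandpile model, scaling limit, Apollonian packing, patterns, solitons}

\begin{abstract}
Let $u$ be the scaling limit of the toppling function for $n$ grains placed at the origin of $\ZZ^2$. We prove that at almost every point of the pile one of two things happens. Either the Hessian of $u$ is the matrix of a circle of the Apollonian band packing, and then the sandpile converges there to the periodic pattern of this circle. Or the Hessian is a rank-one perturbation of such a matrix, as for a family of parallel solitons, and then the point is tied to the boundary of the pile by an explicit formula.

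The second case is possible only for the circles which meet one fixed circle. For every other circle, the region of its pattern is open up to a null set, and $u$ is quadratic on each component. The proof counts ridges and valleys of $u$ minus a quadratic polynomial and does not use explicit solutions.
\end{abstract}
\maketitle

\section{Introduction}

A large pile of sand started from one vertex of $\ZZ^2$ looks like a mosaic. Its pieces are filled with periodic patterns, and some of them are crossed by thin defects. The pieces were studied by S.~Ostojic \cite{Ost} and by D.~Dhar, T.~Sadhu and S.~Chandra \cite{DSC}, who related them to quadratic pieces of the toppling function. The defects are the strings of S.~Caracciolo, G.~Paoletti and A.~Sportiello \cite{CPS}. On the maximal stable background they were constructed by N.~Kalinin and M.~Shkolnikov \cite{KS}, who call them solitons and name the fractal structure of sandpiles as a further goal.

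W.~Pegden and C.~Smart \cite{PS} proved that the pile has a scaling limit. With L.~Levine \cite{LPS1,LPS2} they described the limiting equation by an Apollonian packing, attached a periodic pattern to each circle, and built piecewise quadratic solutions. It was then shown in \cite{PS2} that the patterns do appear wherever the limit is quadratic with the Hessian of a circle. Whether the single-source limit has this form is a separate question. The result of \cite{LPS1} about it is conditional on the presence of three quadratic pieces, and the global structure is left there as a challenge. Explicit solutions are available in other geometries \cite{PS2}, and straight segments in the boundary of the limit shape are studied in \cite{Kal}. Here we treat the whole interior of the pile.

\subsection{The packing and the limit}
Let $\BB$ be the set of closed discs of the {\it band packing}. It is generated by the lines $\operatorname{Re}z\in2\ZZ$ and the unit discs centered at $2k+1+2li$, $k,l\in\ZZ$, by repeatedly inscribing a disc in each curvilinear triangle. The {\it gasket} $K$ is the complement of the interiors of these discs. Put $R(z)=\dist(z,K)$. For $z=a+bi$ and $\rho\in\RR$ write
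$$[z,\rho]=\frac12\begin{pmatrix}2+\rho+a&b\\ b&2+\rho-a\end{pmatrix},\qquad \Gamma=\{[z,\rho]\mid\rho\leq R(z)\}.$$
A disc $F$ with center $z_F$ and radius $r_F\geq0$ gives two matrices $F^\pm=[z_F,\pm r_F]$. For $P\in\BB$ we call $P^+$ a {\it peak}. The {\it cone} of $P$ is the set of matrices $P^+-t\,e\otimes e$ with $|e|=1$, $0\leq t\leq r_P$. It is the part of $\partial\Gamma$ over $P$.

Place $n$ grains at the origin and topple vertices having at least four grains. Let $s_n$ be the final state and $u_n$ the toppling function. We use the following results of \cite{PS,LPS1,LPS2}.
\begin{itemize}
\item The functions $n^{-1}u_n([\sqrt n\,x])$ converge, locally uniformly in $\RR^2\setminus\{0\}$, to a function $u\geq0$ with bounded support.
\item The function $u+\frac1{2\pi}\log|x|$ has bounded Laplacian. This Laplacian is the weak-$*$ limit $s$ of $s_n([\sqrt n\,x])$.
\item Let $\Omega=\{x\ne0\mid u(x)>0\}$. If a quadratic polynomial touches $u$ from below at $x\neq0$, its Hessian is in $\Gamma$. If it touches $u$ from above at $x\in\Omega$, its Hessian is not in the interior of $\Gamma$.
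\end{itemize}
Thus $u\in W^{2,p}_{\rm loc}(\RR^2\setminus\{0\})$ for all $p<\infty$, and $D^2u\in\partial\Gamma$ almost everywhere in $\Omega$. Denote by $\Sigma=\partial\Omega\setminus\{0\}$ the boundary of the pile.

\subsection{Patches and solitons}
For $x\in\Omega$ and a symmetric matrix $M$ let
$$q^x_M(y)=u(x)+\nabla u(x)\cdot(y-x)+\tfrac12(y-x)\cdot M(y-x).$$

\begin{definition}
A disc $P\in\BB$ is {\it inner} if it lies in $\{|z|<2\}$, {\it outer} if it lies in $\{|z|>2\}$, and {\it marginal} otherwise. For a marginal $P$, let $Z_P$ be the set of $x\in\Omega$ such that $q^x_{P^+}\geq0$ everywhere and $q^x_{P^+}(y)=0$ for some $y\in\Sigma$. Let $Z$ be the union of the sets $Z_P$.
\end{definition}

In other words, for $x\in Z_P$ there is a point $y$ on the boundary of the pile with
\begin{equation}\label{eq_Z}
u(x)=\tfrac12(x-y)\cdot P^+(x-y),\qquad \nabla u(x)=P^+(x-y).
\end{equation}
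The matrix $P^+$ is indefinite for outer $P$ and positive semidefinite otherwise, and its trace is at most $3$. Hence $Z\subset\{|\nabla u|^2\leq6u\}$. In particular, $Z$ avoids a neighborhood of the origin.

\begin{theorem}[See a proof in Section~\ref{sec_main}]\label{th_main}
At almost every point of $\Omega\setminus Z$ the Hessian $D^2u$ is a peak. At almost every point of $Z_P$ it belongs to the cone of $P$.
\end{theorem}

So outside $Z$ the density $s$ takes, almost everywhere, only the values $2+r_P$, $P\in\BB$. A matrix $P^+-t\,e\otimes e$ with $t>0$ is the macroscopic Hessian expected for parallel solitons with normal $e$ on the pattern of $P$. In this sense solitons can have positive density only in $Z$.

\begin{theorem}[See a proof in Section~\ref{sec_open}]\label{th_open}
Let $P\in\BB$ be inner or outer. Almost every point of $\{D^2u=P^+\}$ has a neighborhood in which $u$ is a quadratic polynomial.
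\end{theorem}

Hence, up to a null set, $\Omega$ is the union of an open set where $u$ is locally quadratic and of the set where $D^2u$ lies in a marginal cone.

For each $P\in\BB$, a function $o_P:\ZZ^2\to\ZZ$ is constructed in \cite{LPS2} which differs by a periodic function from a quadratic polynomial with Hessian $P^+$. The periodic state $\Delta o_P$ is the {\it pattern} of $P$.

\begin{theorem}[See a proof in Section~\ref{sec_patterns}]\label{th_patterns}
Fix $k>0$. For $x\in\Omega\setminus Z$ let $P(x)$ be the disc given by Theorem~\ref{th_main}. The set of $x\in\Omega\setminus Z$ such that $s_n$ does not coincide with a translate of the pattern of $P(x)$ in the ball of radius $k$ around $[\sqrt n\,x]$ has measure tending to zero as $n\to\infty$.
\end{theorem}

\subsection{Ridges and valleys}
Subtract from $u$ a tangent quadratic polynomial with Hessian in $\Gamma$. A ridge of the difference cannot end inside $\Omega$, and typically it has only three exits: the origin and two directions outside the pile. We show that a point whose Hessian is surrounded by a small circuit of discs would produce four ridges, unless one of the valleys between them ends in a local minimum. Such a minimum has its Hessian in the cone of a disc of the circuit. The area formula then makes the region of this disc pay for all points which it traps. A point whose Hessian is not a peak is trapped infinitely often, and the total area is finite.

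Counting critical points by the topology of level sets is classical for planar elliptic equations, see \cite{AM}. Our use of the gradient map follows the Alexandrov--Bakelman--Pucci method, which was applied to sandpiles in \cite{PS2}. The matrices $F^-$ appear already in \cite{LPS1}. The last step of Theorem~\ref{th_open} is De Giorgi's iteration.

\section{Discs, matrices and comparison}

If $e=e^{i\theta}$ is a unit vector and $\nu=e^{2i\theta}$, then
\begin{equation}\label{eq_form}
e\cdot[z,\rho]e=\tfrac12\big(2+\rho+\langle z,\nu\rangle\big).
\end{equation}
Therefore $[z,\rho]\leq[z',\rho']$ if and only if $|z-z'|\leq\rho'-\rho$, and
\begin{equation}\label{eq_det}
\det([z,\rho]-[z',\rho'])=\tfrac14\big((\rho-\rho')^2-|z-z'|^2\big).
\end{equation}
If two discs $F,P$ are externally tangent, then $F^-\leq P^+$ and the difference has rank one. This includes the case where $F$ is a point of $\partial P$.

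From now on we discard the null set where $\nabla u$ is not differentiable. For $x\in\Omega$ we write $D^2u(x)=[z(x),R(z(x))]$ and denote by $D(x)$ the closed disc with center $z(x)$ and radius $R(z(x))$. It is either a point of $K$ or a subdisc of a disc of $\BB$.

\begin{lemma}\label{lem_comp}
Let $q$ be a quadratic polynomial with Hessian $M$.
\begin{enumerate}[a)]
\item If $M\in\Gamma$ and $W\subset\Omega$ is open with $0\notin\overline W$, then $u-q$ attains its maximum over $\overline W$ on $\partial W$.
\item If $M\in\partial\Gamma$, then $\{x\neq0\mid u<q\}$ has no bounded component.
\end{enumerate}
\end{lemma}
\begin{proof}
Otherwise, for small $\varepsilon>0$, the polynomial $q-\varepsilon|x|^2$ plus a constant touches $u$ from above in case a), and $q+\varepsilon|x|^2$ plus a constant touches $u$ from below in case b). But $M-2\varepsilon I$ is interior to $\Gamma$ in case a), and $M+2\varepsilon I\notin\Gamma$ in case b).
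\end{proof}

An {\it interstice} is an open curvilinear triangle which occurs in the construction of $\BB$. It has three {\it sides}: mutually tangent discs, one of which may be the half-plane beyond a line. Its {\it central disc} cuts it into three smaller interstices, its {\it children}. A point where a disc touches a line is also the point where it touches its mirror image. In this section $c,C$ are positive absolute constants.

\begin{lemma}\label{lem_geom}
Let $I$ be an interstice whose smallest side has radius $\rho$.
\begin{enumerate}[a)]
\item The central disc of $I$ has radius in $[\rho/7,\rho)$, and $\operatorname{diam}I\leq2\sqrt\rho$.
\item If $G\in\BB$ is not a side of $I$ and $r_G\geq\rho$, then $\dist(G,I)\geq c\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\kappa_1,\kappa_2,\kappa_3$ be the curvatures of the sides and $\sigma=\sum_{i<j}\kappa_i\kappa_j$. By the Descartes theorem the central disc has curvature $\sum\kappa_i+2\sqrt\sigma$. The circle through the three tangency points encloses $I$ and has radius $\sigma^{-1/2}\leq\sqrt\rho$. This gives a).

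Three unit discs with disjoint interiors have no common point. By compactness, no ball of radius $c\rho$ meets three discs of radii at least $\rho$ with disjoint interiors. Suppose that such a ball, centered in $I$, meets the interior of $G$. Then it meets at most one side. The ball minus this side is connected, so it lies in $I$. This is impossible because $G$ is too large to lie in $I$.
\end{proof}

\begin{corollary}\label{cor_four}
Let $I_0\supset I_1\supset\dots\supset I_4$ be interstices, each a child of the previous one, with central discs $F_j$. Then $\dist(F_j,I_4)\geq c\,r_{F_j}$ for some $j\leq3$.
\end{corollary}
\begin{proof}
One of $F_0,\dots,F_3$ is not a side of $I_4$, and their radii are comparable.
\end{proof}

\begin{lemma}\label{lem_horn}
Let two discs of radii at least $r$ be externally tangent at $T$, and let $\ell\leq r/4$. A third disc which meets $B(T,\ell)$ and does not overlap them has radius at most $C\ell^2/r$.
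\end{lemma}
\begin{proof}
Invert in the unit circle around $T$. The third disc goes into a strip of width at most $1/r$, and its image has a point at distance at least $1/\ell$ from $T$.
\end{proof}

\begin{lemma}\label{lem_outer}
An outer disc $F$ with $|z_F|\leq5$ is at distance at least $r_F/8$ from the circle $\{|z|=2\}$.
\end{lemma}
\begin{proof}
The numbers $1/r_F$ and $(|z_F|^2-r_F^2)/r_F$ are integers. Indeed, they satisfy the linear Descartes recursion \cite{LMW} and are integers for the initial discs and lines. So $(|z_F|^2-(2+r_F)^2)/r_F$ is an integer, and it is positive. Divide by $|z_F|+2+r_F\leq8$.
\end{proof}

\section{Four ridges and three exits}

\begin{definition}
A {\it frame} $(P,G;F,F')$ consists of discs $P,G\in\BB$ and two discs $F,F'$ of radii less than $2$, not necessarily in $\BB$. We require that $F$ and $F'$ are externally tangent to both $P$ and $G$, and have centers on opposite sides of the line $z_Pz_G$. If $P$ and $G$ are tangent, we also allow $F'$ to be their tangency point.

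A point $x\in\Omega$ is {\it framed} if $z(x)$ is interior to the union of the triangles $z_Pz_Gz_F$ and $z_Pz_Gz_{F'}$, and $D(x)$ is disjoint from $F$ and $F'$.
\end{definition}

Given a frame and $x\in\Omega$, put
$$E_P=\{q^x_{P^+}\leq0\},\qquad E_G=\{q^x_{G^+}\leq0\},\qquad N=\{q^x_{F^-}\leq0\}\cap\{q^x_{F'^-}\leq0\}.$$
Since $F^-,F'^-\leq P^+,G^+$, we have $E_P\cup E_G\subset N$.

\begin{definition}
The frame is {\it admissible} at $x$ if $\Sigma\cap(E_P\cup E_G)$ meets at most two components of $N$. We say that a disc $F$ {\it traps} $x$ if $u-q^x_{F^-}$ has a local minimum somewhere in $\RR^2\setminus\{0\}$.
\end{definition}

\begin{proposition}\label{prop_trap}
Suppose that $x$ is framed and the frame is admissible at $x$. Then $F$ or $F'$ traps $x$. If $F'$ is a point, then $F$ traps $x$.
\end{proposition}
\begin{proof}
Write $A=D^2u(x)$, $z=z(x)$, and omit the superscript $x$.

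{\it Directions.} Let $e_P,e_G,f,f'$ be unit vectors whose complex squares point along $z-z_P$, $z-z_G$, $z_F-z$, $z_{F'}-z$. The function $R$ is $1$-Lipschitz, and $D(x)$ is disjoint from $F,F'$. So \eqref{eq_form} gives
\begin{equation}\label{eq_signs}
\begin{gathered}
e_P\cdot(A-P^+)e_P\geq0,\qquad e_G\cdot(A-G^+)e_G\geq0,\\
f\cdot(A-F^-)f<0,\qquad f'\cdot(A-F'^-)f'<0 .
\end{gathered}
\end{equation}
If $z$ is interior to the triangle $z_Pz_Gz_F$, then $z_F-z$ is in the open cone spanned by $z-z_P$ and $z-z_G$. The vector $z_{F'}-z$ is not in its closure, because $z$ is not in the other triangle. The case of the other triangle is symmetric. If $z$ is on the segment $z_Pz_G$, then $z_F$ and $z_{F'}$ lie on its opposite sides. In all cases the four squares come in the cyclic order $e_P^2,f^2,e_G^2,f'^2$ or its reverse. Therefore the four rays from $x$ along $\pm f,\pm f'$ bound four angles, each containing one of $\pm e_P,\pm e_G$.

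{\it Valleys.} Suppose that neither $V=\{u<q_{F^-}\}$ nor $V'=\{u<q_{F'^-}\}$ has a bounded component. We will get a contradiction. This proves the proposition: a bounded component contains a local minimum, and Lemma~\ref{lem_comp}b excludes it when $F'$ is a point.

The set $\Sigma$ is compact and $N$ is semialgebraic. So we can take an open disc $O\supset\overline\Omega$ so large that points of $\Sigma$ which lie in one component of $N$ lie in one component of $N\cap O$. By \eqref{eq_signs}, short initial segments of the four rays lie in $V$ or $V'$, apart from the point $x$. Continue them inside $V$ or $V'$ by polygonal paths until they reach $\partial O$. Let $L$ be the union of these four paths, which may cross one another. The set $L$ avoids the origin. It also avoids $N$, because at each of its points one of $q_{F^-},q_{F'^-}$ is positive.

The four angles at $x$ belong to four different components of $O\setminus L$. Indeed, otherwise a Jordan curve in $O$ meets $L$ only at $x$ and encloses the beginning of one of the paths, although this path reaches $\partial O$.

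{\it Ridges.} Let $S$ be one of these components, say the one entered by $e_P$. We claim that $S$ contains the origin or a point of $\Sigma\cap E_P$. Suppose not, and put $W=S\cap\Omega$, $g=u-q_{P^+}$. Then $g<0$ on $\partial W\setminus\{x\}$. On $L$ this follows from $q_{F^-},q_{F'^-}\leq q_{P^+}$, and on $\Sigma\cap S$ from $u=0<q_{P^+}$. By \eqref{eq_signs} and compactness, there is $a>0$ with $g(y)\leq-a|y-x|^2$ on $\partial W$. Lemma~\ref{lem_comp}a gives, for $\varepsilon>0$,
$$g(y)+\varepsilon\,e_P\cdot(y-x)\leq\frac{\varepsilon^2}{4a}\qquad\text{for }y\in W.$$
At $y=x+(\varepsilon/a)e_P$ the left side is at least $\varepsilon^2/a-o(\varepsilon^2)$, by \eqref{eq_signs}. This proves the claim.

Hence at least three components of $O\setminus L$ meet $\Sigma\cap(E_P\cup E_G)$. By admissibility this set is covered by two connected subsets of $O\setminus L$, a contradiction.
\end{proof}

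\begin{lemma}\label{lem_adm}
\begin{enumerate}[a)]
\item If both of $P,G$ are outer, or neither is, then the frame is admissible at every point.
\item Let $P\in\BB$ and $x_0\in\Omega\setminus Z$. There are $\delta>0$ and a neighborhood $U$ of $x_0$ with the following property. Every frame $(P,G;F,F')$ with $G$ tangent to $P$ and $r_F,r_{F'}<\delta$ is admissible at all points of $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $P$ is not outer, then $E_P$ is convex. If $P$ is outer, then $E_P$ has at most two components. In that case, for any $e$ with $e\cdot P^+e<0$, each component contains $te$ for all large $t$ or for all large $-t$.

a) Only the case of two outer discs needs an argument. The matrices $F^-,F'^-$ have positive trace. So each of them is negative on an arc of the $\nu$-circle in \eqref{eq_form} which is shorter than a half-circle. The intersection of these two arcs is an arc, and it contains the negative directions of $P^+$ and $G^+$. It defines two opposite angles in the plane. Far from the origin, $N$ connects each component of $E_P$ and of $E_G$ to one of these two angles.

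b) If $q^{x_0}_{P^+}>0$ on $\Sigma$, then the same holds for $x$ near $x_0$, and only $E_G$ matters. If $q^{x_0}_{P^+}\geq0$ everywhere with a zero on $\Sigma$, then $P$ is inner because $x_0\notin Z$. No disc tangent to $P$ is then outer, and a) applies.

It remains to consider the case where $q^{x_0}_{P^+}(y)<0$ for some $y$. We have $G^+\leq P^++r_GI$. So $y\in E_P\cap E_G$ whenever $x$ is near $x_0$ and $r_G$ is small. Then either a) applies, or one of the two sets is convex and their union has at most two components.

Finitely many discs $G$ remain, and by a) we may assume that exactly one of $P,G$ is outer. Call it $H'$, call the other one $H$, and let $T$ be their tangency point. The disc $H$ is marginal and $x_0\notin Z_H$. If $q^{x_0}_{H^+}>0$ on $\Sigma$, we conclude as above. Otherwise $q^{x_0}_{H^+}(y)<0$ for some $y$, hence $q^{x_0}_{[T,0]}(y)<0$. The matrix $[T,0]\leq H'^+$ is indefinite. So a path in $\{q^{x_0}_{[T,0]}<0\}$ joins $y$ to a point of $\{q^{x_0}_{H'^+}<0\}$. When $F,F'$ are small, $F^-$ and $F'^-$ are close to $[T,0]$. Then, for $x$ near $x_0$, this path lies in $N$ and joins the convex set $E_H$ to $E_{H'}$.
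\end{proof}

\section{The area of the trapped set}

For a disc $F$ with $0<r_F<2$, let $X_F$ be the set of $x\in\Omega$ which are trapped by $F$ and satisfy $D(x)\cap F=\emptyset$. It is measurable, since the set of slopes at local minima of $u(x)-\frac12x\cdot F^-x$ is $\sigma$-compact.

\begin{proposition}\label{prop_area}
The following inequality holds:
$$\int_{X_F}|\det(D^2u-F^-)|\leq3\int_{\Omega\cap\{D^2u>F^-\}}\det(D^2u-F^-).$$
\end{proposition}
\begin{proof}
Consider the map $g(x)=\nabla u(x)-F^-x$ on $\RR^2\setminus\{0\}$. It belongs to $W^{1,p}_{\rm loc}$ with $p>2$, so it sends null sets to null sets and satisfies the area formula \cite{MM}. Hence for almost every $\xi$ the map $g$ has an invertible derivative at every point of $g^{-1}(\xi)$, and $D^2u=0$ at those points of $g^{-1}(\xi)$ where $u=0$.

Fix such a $\xi$. Remove a small disc around the origin from a large disc, so that the resulting annulus contains all of $g^{-1}(\xi)\cap\Omega$ and $g\neq\xi$ on its boundary. Let $n_+,n_-,n_0$ be the numbers of preimages in the annulus at which $D^2u-F^-$ is positive definite, negative definite, and indefinite. On the small circle $g\approx-x/(2\pi|x|^2)$, so the winding number of $g-\xi$ is $1$. On the large circle $g=-F^-x$. So the winding number there is at least $-1$, and it is at least $0$ if $F^->0$.

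A preimage counted by $n_-$ is not in $\Omega$, because $F^-\in\Gamma$ while $D^2u\in\partial\Gamma$ in $\Omega$. So it satisfies $F^->0$ and $-F^-x=\xi$, and there is at most one. The degree of $g$ over $\xi$ is $n_++n_--n_0$. In both cases we obtain
$$n_0\leq n_++2.$$
The preimages counted by $n_+$ lie in $\Omega$, because $\operatorname{tr}F^->0$.

Suppose that $\xi=g(x)$ with $x\in X_F$. By \eqref{eq_det}, $x$ is counted by $n_0$. A local minimum of $u-q^x_{F^-}$ is another preimage of $\xi$, and it is counted by $n_+$. Thus $n_+\geq1$, and $\xi$ has at most $3n_+$ preimages in $X_F$. Integrate over $\xi$.
\end{proof}

The condition $D^2u(x)>F^-$ means that $D(x)$ meets the interior of $F$. If $F\in\BB$, this forces $z(x)$ to be interior to $F$, and then $\det(D^2u-F^-)\leq r_F^2$. Define the {\it weight}
$$w_F(x)=r_F^{-2}\,|\det(D^2u(x)-F^-)|\ \text{ for }x\in X_F,\qquad w_F(x)=0\ \text{ otherwise.}$$
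By \eqref{eq_det},
\begin{equation}\label{eq_weight}
w_F(x)\geq\frac{\dist(D(x),F)}{2r_F}\qquad\text{for }x\in X_F.
\end{equation}

\begin{corollary}\label{cor_sum}
For $F\in\BB$ we have $\int w_F\leq3\,|\{x\in\Omega\mid z(x)\in\operatorname{int}F\}|$. Consequently $\sum_{F\in\BB}w_F(x)<\infty$ for almost every $x\in\Omega$.
\end{corollary}

We will also use that the determinant is affine along rank-one lines. Let $F$ be externally tangent to $P\in\BB$. Let $A=P^+-t\,e\otimes e$ and $[\zeta,0]=P^+-r_P\,e\otimes e$. Then
\begin{equation}\label{eq_ruling}
\det(A-F^-)=\frac t{r_P}\det([\zeta,0]-F^-).
\end{equation}
For $t>0$ we call $\zeta\in\partial P$ the {\it foot} of $A$. The foot of $[\zeta,0]$ is $\zeta$ for every $\zeta\in K$. So each matrix of $\partial\Gamma$ which is not a peak has a foot in $K$.

\section{Proof of Theorem~\ref{th_main}}\label{sec_main}

We begin with the second assertion. If $P^+$ is invertible, \eqref{eq_Z} gives $2u=\nabla u\cdot(P^+)^{-1}\nabla u$ on $Z_P$. Differentiating at a density point, we get $(D^2u-P^+)(x-y)=0$, and $x\neq y$. If $P^+e=0$ for some $e\ne0$, then $e\cdot\nabla u=0$ on $Z_P$, so $(D^2u-P^+)e=0$ almost everywhere on $Z_P$. In both cases $\det(D^2u-P^+)=0$. By \eqref{eq_det}, $D(x)$ and $P$ are then equal or internally tangent. Therefore $D(x)\subset P$, and $D^2u$ is in the cone of $P$.

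For the first assertion we show that the points of $\Omega\setminus Z$ whose Hessian has a foot $\zeta$ form a null set. There are four cases.

\subsection{The foot is a tangency point}
There are countably many tangency points, so this case is settled by the following lemma.

\begin{lemma}\label{lem_cusp}
Let $P,G\in\BB$ be tangent at $T$. Every $x_0\in\Omega\setminus Z$ has a neighborhood $U$ such that
\begin{enumerate}[a)]
\item $|\{x\in U\mid |z(x)-T|<\ell\}|=O(\ell^2)$ as $\ell\to0$;
\item the set of $x\in U$ whose Hessian has foot $T$ is null.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $U$ from Lemma~\ref{lem_adm}b. Let $F,F'$ be the two small discs tangent to $P$ and $G$ with centers at distance $\ell$ from $T$. Their radii are $O(\ell^2)$. By Lemma~\ref{lem_horn}, so is the radius of any $D(x)$ which meets their interiors. Hence the right side in Proposition~\ref{prop_area} is $O(\ell^4)$ for both discs.

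If $|z(x)-T|<\ell/10$, then $x$ is framed by $(P,G;F,F')$, and both determinants $\det(D^2u-F^-)$, $\det(D^2u-F'^-)$ are less than $-\ell^2/8$. By Proposition~\ref{prop_trap} such an $x\in U$ lies in $X_F\cup X_{F'}$. This gives a).

Now let $D^2u(x)=P^+-t\,e\otimes e$ have foot $T$, with $t\geq t_0>0$. Again $x$ is framed, and by \eqref{eq_ruling} both determinants are less than $-t_0\ell^2/(8r_P)$. So these points of $U$ have measure $O(\ell^2/t_0)$ for every small $\ell$. The same applies to the cone of $G$.
\end{proof}

\subsection{The foot is another point of a circle}
Let $D^2u(x)=P^+-t\,e\otimes e$ with $t>0$, and suppose that the foot $\zeta\in\partial P$ is not a tangency point. Consider the nested interstices $I_j$ whose closures contain $\zeta$, and their central discs $F_j$. For large $j$ the sides of $I_{j+1}$ are $P$, $F_j$ and a disc $G\in\BB$. Let $T$ be the tangency point of $P$ and $G$.

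The point $x$ is framed by $(P,G;F_j,T)$. If $x\notin Z$, this frame is admissible for large $j$, so $F_j$ traps $x$. By Corollary~\ref{cor_four}, \eqref{eq_det} and \eqref{eq_ruling}, we have $w_{F_j}(x)\geq c\,t/r_P$ for infinitely many $j$. By Corollary~\ref{cor_sum}, such points $x$ form a null set.

\subsection{The foot is on no circle and on no line}
Here $D^2u(x)=[\zeta,0]$, and $\zeta$ lies in nested interstices $I_j$ with central discs $F_j$. Each disc or line is a side of only finitely many $I_j$, so the sides shrink to $\zeta$. For large $j$, the point $x$ is framed by any two sides of $I_j$, the third side, and the tangency point of the first two. By Lemma~\ref{lem_adm}a, the third side traps $x$ whenever both or neither of the first two are outer.

Suppose that for all large $j$ either all sides of $I_j$ are outer or none is. This always holds if $|\zeta|\neq2$. Then every $F_j$ with large $j$ traps $x$. Corollary~\ref{cor_four} and \eqref{eq_weight} give $\sum_Fw_F(x)=\infty$.

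Otherwise $|\zeta|=2$, and infinitely many $I_j$ have an outer side. The circle $\{|z|=2\}$ passes through $I_j$ and meets each side in an arc or not at all. Since $I_j$ is small, it must meet at least two sides. These two are not outer, so the outer side traps $x$. Its weight is at least $1/16$ by Lemma~\ref{lem_outer} and \eqref{eq_weight}. Again $\sum_Fw_F(x)=\infty$, and Corollary~\ref{cor_sum} applies.

\subsection{The foot is another point of a line}
Fix a line $\operatorname{Re}z=2m$. The discs tangent to it from the right are the Ford discs. They have radii $1/q^2$ and touch the line at the points $2m+2pi/q$, where $p/q$ is a reduced fraction. Write $T_F$ for the point where a Ford disc $F$ touches the line, and $\tilde F$ for the mirror image of $F$. A {\it Farey pair} is a pair of tangent Ford discs.

Let $D^2u(x)=[\zeta,0]$, where $\zeta$ is on the line and is not a tangency point. Then $|\zeta|\neq2$. So all frames made of small discs near $\zeta$ are admissible, by Lemma~\ref{lem_adm}a.

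Fix a small absolute constant $\lambda>0$. We say that $\zeta$ {\it hugs} $F$ if $|\zeta-T_F|<\lambda r_F/10$. There are infinitely many Farey pairs $(F,G)$ which {\it surround} $\zeta$, meaning that $\zeta$ is between $T_F$ and $T_G$, and their radii tend to zero. For such a pair, $x$ is framed by $(G,\tilde F;F,\tilde G)$. So for small pairs $x$ is trapped by $F$ or by $\tilde G$. If $\zeta$ hugs neither $F$ nor $G$, the corresponding weight is at least $\lambda^2/400$. By Corollary~\ref{cor_sum}, for almost every $x$ this happens only finitely often.

It therefore suffices to fix $k$ and treat the following set $E$ of feet. A point $\zeta$ of the line which is not a tangency point belongs to $E$ if it hugs a member of every Farey pair which surrounds it and has radii less than $1/k$.

Let $r_F<1/k$. On either side of $T_F$ there is a Farey neighbor $G$ of $F$ with $r_G\leq r_F<|T_G-T_F|$. It is the neighbor with denominator in $[q,2q)$. Using these two pairs, we see that
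\begin{equation}\label{eq_gap}
E\ \text{ has no point }\zeta\text{ with }\ \lambda r_F/10\leq|\zeta-T_F|\leq r_F/2 .
\end{equation}
Let $\mathcal F$ be the following family of auxiliary discs. For each Ford disc $F$ with $r_F<1/k$ which is hugged by a point of $E$, take the two discs $F^*$ tangent to $F$ and $\tilde F$ whose centers lie on the line at distance $\lambda r_F$ from $T_F$. Their radii are about $\lambda^2r_F/2$.

If $D(x')$ meets the interior of $F^*$, its radius is at most $C\lambda^2r_F$ by Lemma~\ref{lem_horn}. Then \eqref{eq_gap} gives, for small $\lambda$,
$$\lambda r_F/2\leq\dist(z(x'),E)\leq2\lambda r_F,\qquad|z(x')-T_F|\leq2\lambda r_F.$$
Ford discs do not overlap, so for a given $x'$ this can hold only for a bounded number of discs $F$. Proposition~\ref{prop_area} now yields
$$\sum_{F^*\in\mathcal F}\int w_{F^*}\leq C(\lambda)|\Omega|.$$
On the other hand, every $\zeta\in E$ hugs infinitely many discs $F$. For each of them take $F^*$ on the side of $\zeta$. Then $x$ is framed by $(F,\tilde F;F^*,T_F)$. So, for small $F$, it is trapped by $F^*$ with weight at least $1$. Hence the points $x$ with foot in $E$ form a null set. This finishes the proof of Theorem~\ref{th_main}.\qed

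\section{Proof of Theorem~\ref{th_open}}\label{sec_open}

Fix a disc $P\in\BB$ which is not marginal, and put $r=r_P$. In this section constants may depend on $P$ and on the neighborhood $U$ below. Let
$$d(x)=R(z(x))+\dist(z(x),\partial P).$$
This is comparable to the distance from $D^2u(x)$ to the rim $\{[\zeta,0]\mid\zeta\in\partial P\}$ of the cone of $P$.

\subsection{Few points have their Hessian near the rim}

\begin{proposition}\label{prop_rim}
There is $\delta>0$ such that every $x_0\in\Omega\setminus Z$ has a neighborhood $U$ on which $d^{-\delta}$ is integrable.
\end{proposition}
\begin{proof}
Call a point of $\partial P$ {\it special} if $P$ touches a line or a marginal disc there. Marginal discs which come close to $P$ have radii bounded below, so there are finitely many special points. Choose $U$ so that Lemma~\ref{lem_cusp} holds for all of them.

Call an interstice {\it good} if $P$ is one of its sides and its closure contains no special point. Two of the children of a good interstice are again good. Starting from the maximal good interstices, which are disjoint, this defines generations $0,1,2,\dots$ of good interstices. Let $m_k$ be the measure of the set of $x\in\Omega$ such that $z(x)$ lies in a good interstice of generation $k$.

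Let $I$ be good with central disc $F$, and let $z(x)$ lie in its child with sides $P,G,F$. The disc $G$ is not marginal, so both or neither of $P,G$ are outer. If $D(x)\cap F=\emptyset$, then $x$ is framed by $P,G,F$ and the tangency point of $P$ and $G$. So $F$ traps $x$. By Corollary~\ref{cor_four} and \eqref{eq_weight}, at every point counted by $m_{k+4}$ the central discs of generations $k,\dots,k+3$ have total weight at least $c$. The interiors of these discs are disjoint, lie in generation $k$, and avoid generation $k+4$. Corollary~\ref{cor_sum} gives
$$c\,m_{k+4}\leq3(m_k-m_{k+4}).$$
Hence $m_k$ decays exponentially.

Let $\eta$ be small and $\ell=\eta^{1/4}$. The points $x\in U$ with $z(x)$ within $\ell$ of a special point have measure $O(\eta^{1/2})$. Consider any other $x\in U$ with $d(x)<c\eta$.

A point of a marginal disc, or a point separated from $P$ by a line, is at distance at least $c\ell^2$ from $\partial P$ unless it is within $\ell$ of a special point. So $z(x)$ is neither. By Theorem~\ref{th_main} we may assume that $D^2u(x)$ is a peak. Its radius is less than $c\eta$, so $z(x)$ lies in one of the three or four largest interstices with side $P$.

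Follow the nested interstices containing $z(x)$. As long as the central disc has radius at least $\eta$, the point $z(x)$ is not in this disc. By Lemma~\ref{lem_geom}b it is also not in the child which does not have $P$ as a side. So we reach an interstice with side $P$ whose central disc has radius less than $\eta$. By Lemma~\ref{lem_geom}a, the interstices of this sequence are good as soon as the central radius is below $c\ell^2$, and at least $c\log(1/\eta)$ further steps follow. Thus $x$ is counted by $m_k$ with $k\geq c\log(1/\eta)$.

We have shown that $|\{x\in U\mid d(x)<\eta\}|$ is bounded by a positive power of $\eta$, and the proposition follows.
\end{proof}

\subsection{Comparison with the convex envelope}
By Theorem~\ref{th_main}, almost every point $x_0$ with $D^2u(x_0)=P^+$ lies outside $Z$. Countably many neighborhoods from Proposition~\ref{prop_rim} cover these points, so almost every such $x_0$ is a Lebesgue point of $d^{-\delta}$. Fix one. For small $\varepsilon$ consider, on the closed unit disc $\overline B_1$,
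$$\varphi(y)=\varepsilon^{-2}\big(u-q^{x_0}_{P^-}\big)(x_0+\varepsilon y).$$
Since $P^+-P^-=rI$, we have $|\varphi-r|y|^2/2|\leq\kappa$, where $\kappa\to0$ as $\varepsilon\to0$. We regard $D^2u$ and $d$ as functions of $y$. Then $\int_{B_1}d^{-\delta}$ stays bounded as $\varepsilon\to0$.

Let $\varphi^*(p)=\max_{\overline B_1}(p\cdot y-\varphi(y))$, and let $\tilde\varphi$ be the convex envelope of $\varphi$. If $\kappa$ is small, the subgradients of $\tilde\varphi$ on $B_{1/2}$ lie in the disc $\Pi=\{|p|<3r/4\}$. Also, for $p\in\Pi$ the maximum is attained only inside $B_1$.

By the area formula, for almost every $p\in\Pi$ we have $D^2\varphi>0$ at the maximum point. There $D^2u>P^-$, so $D^2u$ lies in the cone of $P$ and $D^2\varphi\leq rI$. It follows that $D^2\varphi^*\geq I/r$ almost everywhere in $\Pi$. As $\varphi^*$ is convex, so is $\varphi^*-|p|^2/(2r)$. Therefore $\tilde\varphi\in C^{1,1}(B_{1/2})$ and $0\leq D^2\tilde\varphi\leq rI$.

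Put $v=\varphi-\tilde\varphi$ on $B_{1/2}$, so that $0\leq v\leq2\kappa$. Almost everywhere on $\{v=0\}$ we have $D^2v=0$. Each point of $\{v>0\}$ is interior to a segment on which $\tilde\varphi$ is affine. So almost everywhere on $\{v>0\}$ we have $D^2\tilde\varphi=\mu\,e\otimes e$ with $|e|=1$ and $0\leq\mu\leq r$. At these points
$$\Delta v=(\Delta u-2)+(r-\mu),$$
and both terms are nonnegative. The matrix $P^-+r\,e\otimes e$ lies on the rim. We conclude that
\begin{equation}\label{eq_v}
0\leq\Delta v\leq C\ \text{ in }B_{1/2},\qquad d\leq C|D^2v|\ \text{ a.e. on }\{v>0\}.
\end{equation}

\subsection{Iteration}
Let $S(\rho)=\sup_{B_\rho}v$, and take $1/4\leq\rho-2h<\rho\leq1/2$. Testing $\Delta v\geq0$ against a cutoff function gives $\int_{B_{\rho-h/2}}\Delta v\leq Ch^{-2}S(\rho)$. Since $\Delta v$ and $v$ are bounded, the interior $W^{2,2}$ estimate gives
$$\int_{B_{\rho-h}}|D^2v|^2\leq Ch^{-4}S(\rho).$$
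Put $\gamma=\delta/(2+\delta)$. By \eqref{eq_v} and H\"older's inequality,
$$|\{v>0\}\cap B_{\rho-h}|\leq C\Big(\int_{B_1}d^{-\delta}\Big)^{1-\gamma}\Big(\int_{B_{\rho-h}}|D^2v|^2\Big)^{\gamma}\leq Ch^{-4}S(\rho)^\gamma.$$
The mean value inequality for the subharmonic function $v$ now yields
$$S(\rho-2h)\leq Ch^{-2}\,|\{v>0\}\cap B_{\rho-h}|\,S(\rho)\leq Ch^{-6}S(\rho)^{1+\gamma}.$$
Apply this with $\rho_j=\frac14+2^{-j-2}$. We get $S(\rho_{j+1})\leq C\,64^jS(\rho_j)^{1+\gamma}$, with $C$ independent of $\varepsilon$. For small $\kappa$ it follows that $S(\rho_j)\to0$, so $v=0$ in $B_{1/4}$.

Thus $P^-\leq D^2u\leq P^+$ near $x_0$, and so $D^2u$ lies in the cone of $P$. It is almost nowhere on the rim, because $d^{-\delta}$ is integrable. Off the rim, the cone of $P$ is disjoint from all marginal cones. By Theorem~\ref{th_main}, $D^2u=P^+$ almost everywhere near $x_0$, and hence $u$ is quadratic there.\qed

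\section{Proof of Theorem~\ref{th_patterns}}\label{sec_patterns}

A function $f:\ZZ^2\to\ZZ$ is {\it recurrent} in a set $X$ if $\Delta f\leq3$ in $X$ and it has the following property. Whenever $Y\subset X$ is finite and an integer-valued function $f'$ satisfies $\Delta f'\leq3$ in $Y$, the maximum of $f-f'$ over $Y$ is at most its maximum over the outer boundary of $Y$. By the least action principle \cite{FLP}, $u_n$ is recurrent in $\{u_n>0\}\setminus\{0\}$. Indeed, otherwise we could decrease $u_n$ by one on the set where this maximum is attained.

We use the pattern stability theorem of \cite{PS2} in the following form. (There the bound is $\Delta f\leq2$; the two versions differ by adding $x_1(x_1+1)/2$.) For $P\in\BB$ and $k>0$ there is a constant $C$ with the following property. Let $h\geq C$ and $L\geq Ch$. Let $f$ be recurrent in a ball of radius $L$, with $|f-o_P|\leq h^2$ there. Then, for all but a fraction $Ch/L$ of the points of the ball, $\Delta f$ coincides with a translate of $\Delta o_P$ within distance $k$ of the point.

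Fix $P$ and a small $\kappa>0$. If $D^2u(x_0)=P^+$, then $|u-q^{x_0}_{P^+}|\leq\kappa\varepsilon^2$ on $B(x_0,\varepsilon)$ for all small $\varepsilon$. Put $L=\varepsilon\sqrt n$. For large $n$ we can subtract an integer affine function from $u_n$ so that the result is within $2\kappa L^2$ of $o_P$ on the ball of radius $L$ around $\sqrt n\,x_0$. Indeed, rounding the slope costs only $O(L)$. So the exceptional points occupy a fraction at most $C\sqrt\kappa$ of this ball.

By Vitali's theorem, finitely many disjoint balls of this kind cover $\{D^2u=P^+\}$ up to a set of measure $\kappa$. Let $n\to\infty$ and then $\kappa\to0$. By Theorem~\ref{th_main}, finitely many of the sets $\{D^2u=P^+\}$ cover $\Omega\setminus Z$ up to a set of arbitrarily small measure. This finishes the proof.\qed

\section{Discussion}

\subsection{The marginal cones}
We did not decide whether $t>0$ really occurs on a subset of $Z$ of positive measure, and we did not describe $s_n$ there. The proof of Theorem~\ref{th_main} shows that, for invertible $P^+$, the normal $e$ is perpendicular to $x-y$ in \eqref{eq_Z}. So we expect $Z_P$ to be filled with a fan of solitons running from the boundary of the pile into the pattern of $P$. Making this precise requires a theory of solitons, as in \cite{KS}, for all Apollonian backgrounds.

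We also did not prove Theorem~\ref{th_open} for marginal discs. The exponential decay in Proposition~\ref{prop_rim} needs frames which are admissible in all of $\Omega$.

\subsection{Shapes of the patches}
Theorem~\ref{th_open} produces quadratic patches, but it does not determine their shapes or show how they touch. To apply the corollary of \cite{LPS1} on Apollonian triangulations, one needs to know that the patches of tangent discs meet in the way assumed there.

\subsection{Other boundary conditions}
The single source entered the proof through two counts: the three exits in Proposition~\ref{prop_trap} and the winding numbers in Proposition~\ref{prop_area}. Some such restriction is necessary. The identity of the sandpile group of a square has a macroscopic central square of constant height \cite{Sq}. Its height two corresponds to the tangency point $[0,0]$, which is not a peak. In that geometry the boundary offers four exits to the ridges.

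\end{document}
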